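\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{On dense subgroups of isometry groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the countable dense subgroups of the isometry groups of the Urysohn space and the Gurarij space. For the Urysohn space they are exactly the groups without mixed identities. For the Gurarij space they are these groups and their central extensions by a group of order two. In particular, Hall's universal group embeds densely in the linear isometry group of the Gurarij space, which answers a question of Etedadialiabadi and Gao. For the rational Urysohn space and the random graph, we show that the countable dense locally finite subgroups are exactly the omnigenous groups. We also show that the isometry group of each countable Urysohn space can be recovered from a single $2$-generated dense subgroup. The same construction gives infinite groups of every finite transitivity degree $k\geq 2$.
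\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the following approximation theorem for the Urysohn space $\UU$ and the rational Urysohn space $\QQ\UU$.

\begin{thm}[Vershik \cite{V}, Pestov \cite{P}, Solecki; see \cite{R}]\label{thm_old}
Each of the groups $\Iso(\UU)$ and $\Iso(\QQ\UU)$ has a countable dense locally finite subgroup.
\end{thm}

Etedadialiabadi--Gao \cite{EG} generalized this theorem to separable ultraextensive metric spaces. They asked whether it also holds for the homeomorphism group of the Hilbert cube and for the linear isometry group $\Iso(\GG)$ of the Gurarij space \cite[Questions 2 and 3]{EG}. Behind these results and questions lies a more general problem: which countable groups occur as dense subgroups of a given isometry group?

Two algebraic notions are known to be relevant. A group $\Gamma$ is {\it mixed identity free}, or {\it MIF}, if for every nontrivial $\omega\in\Gamma*\langle t\rangle$ there is $\gamma\in\Gamma$ with $\omega(\gamma)\neq1$. A locally finite group $\Gamma$ is {\it omnigenous} if, whenever $G\leq\Gamma$ is finite and $L$ is a finite group containing $G$, there are a finite group $K$ with $G\leq K\leq\Gamma$ and an epimorphism $K\to L$ which is the identity on $G$.

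Etedadialiabadi--Gao--Le Ma\^itre--Melleray \cite{EGLMM} proved Vershik's conjecture that Hall's universal locally finite group embeds densely in $\Iso(\UU)$. For the Urysohn space $\UU_\Delta$ with a countable set $\Delta$ of distances, they showed that every countable omnigenous group embeds densely in $\Iso(\UU_\Delta)$, and that every dense subgroup is MIF when $|\Delta|\geq2$. Fima--Le Ma\^itre--Melleray--Moon \cite{FLMM} found many further dense subgroups among groups acting on trees. These results leave a wide gap between the necessary condition and the sufficient ones. Our first main result closes the gap for $\UU$ and for the Urysohn sphere $\UU_1$.

\begin{thm}\label{thm_U}
For a countable group $\Gamma$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\Gamma$ is MIF;
\item[(ii)] $\Gamma$ is isomorphic to a dense subgroup of $\Iso(\UU)$;
\item[(iii)] $\Gamma$ is isomorphic to a dense subgroup of $\Iso(\UU_1)$.
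\end{enumerate}
\end{thm}

Our second main result solves the same problem for the real Gurarij space.

\begin{thm}\label{thm_G}
A countable group $\Gamma$ is isomorphic to a dense subgroup of $\Iso(\GG)$ if and only if its center $Z(\Gamma)$ has at most two elements and $\Gamma/Z(\Gamma)$ is MIF.
\end{thm}

It follows that Hall's group embeds densely in $\Iso(\GG)$, so Question 3 of \cite{EG} has a positive answer. This is so although the Hrushovski property, the usual source of dense locally finite subgroups, fails for finite-dimensional polyhedral spaces (Kurka--Malicki \cite{KM}). It also follows that $\Iso(\UU)$ and $\Iso(\GG)$ have dense locally finite $p$-subgroups for every prime $p$. Question 2 of \cite{EG} has a negative answer for an elementary reason (Proposition~\ref{cube}).

The countable spaces $\UU_\Delta$ behave differently. For locally finite groups we prove the converse of the embedding theorem of \cite{EGLMM}.

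\begin{thm}\label{thm_omni}
Let $\Delta$ be $\QQ_+$, or $\QQ\cap(0,1]$, or a distance value set with at least two elements whose bounded subsets are finite. A countable locally finite group is isomorphic to a dense subgroup of $\Iso(\UU_\Delta)$ if and only if it is omnigenous.
\end{thm}

This covers $\QQ\UU$ and the random graph, which is $\UU_{\{1,2\}}$. Thus their automorphism groups have the same countable dense locally finite subgroups. Without local finiteness, the answer depends on the space as strongly as it can.

\begin{thm}\label{thm_rigid}
For every countable distance value set $\Delta$, the group $\Iso(\UU_\Delta)$ has a $2$-generated dense subgroup $\Gamma$ with the following property. If $\Lambda$ is a countable distance value set and $\psi:\Gamma\to\Iso(\UU_\Lambda)$ is a homomorphism with dense image, then there is a bijection $\theta:\UU_\Delta\to\UU_\Lambda$ with $\psi(\gamma)=\theta\gamma\theta^{-1}$ for all $\gamma\in\Gamma$. In particular, $\theta\Iso(\UU_\Delta)\theta^{-1}=\Iso(\UU_\Lambda)$.
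\end{thm}

For $\Delta=\{1,2\}$ we get a dense group of automorphisms of the random graph with no highly transitive action. For $\Delta=\{1\}$ we get a $2$-generated group with exactly one highly transitive action; compare the classification results of Le Boudec--Matte Bon \cite{LM2}. The {\it transitivity degree} of a group is the supremum of all $k$ for which it has a faithful $k$-transitive action. To our knowledge, no infinite group of finite transitivity degree greater than $3$ was known (see \cite{HO} \cite{LM1}).

\begin{thm}\label{thm_td}
For every $k\geq2$ there is an infinite $2$-generated group of transitivity degree exactly $k$.
\end{thm}

All our constructions first solve an extension problem over $\Gamma*\langle t\rangle$ and then pass to a quotient. The use of the MIF condition for this purpose follows Hull--Osin \cite{HO} and Jarnevic--Osin--Oyakawa \cite{JOO}. The latter showed that generic integer-valued length functions on MIF groups all give the same universal Cayley graph. Invariant Urysohn metrics on groups go back to Cameron--Vershik \cite{CV}. In the linear case the consistency of a norm is not a finite condition, and we need an additional cutoff argument. For Theorems~\ref{thm_rigid} and \ref{thm_td} the quotients come from a theorem of Minasyan \cite{M2}, which we iterate in the manner of Ol'shanskii \cite{O}.

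The plan of the paper is the following. Section 2 collects facts on Urysohn spaces, mixed identities and weighted graphs. Sections 3 and 4 treat the Urysohn space and the Gurarij space. Section 5 is about locally finite groups and contains the proof of Theorem~\ref{thm_omni}. Theorems~\ref{thm_rigid} and \ref{thm_td} are proved in Section 6, and Section 7 lists some questions.

\section{Preliminaries}

\subsection{Urysohn spaces}
A {\it distance value set} is a nonempty $\Delta\subseteq(0,\infty)$ such that $\min\{r+s,D\}\in\Delta$ for all $r,s\in\Delta$, where $D=\sup\Delta\leq\infty$. A {\it $\Delta$-metric} is a metric whose nonzero values lie in $\Delta$. A {\it Kat\v{e}tov function} on a finite subset $Y$ of a $\Delta$-metric space is a map $f:Y\to\Delta$ with
$$|f(y)-f(y')|\leq d(y,y')\leq f(y)+f(y')\qquad(y,y'\in Y).$$
A point $x$ {\it realizes} $f$ if $d(x,y)=f(y)$ for all $y\in Y$. The space has the {\it extension property} if every such $f$ is realized. If $Y\neq\emptyset$, the formula
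\begin{equation}\label{katetov}
f(z)=\min\big\{D,\ \min_{y\in Y}(f(y)+d(y,z))\big\}
\end{equation}
extends $f$ to a Kat\v{e}tov function on any larger finite set. So in a space with the extension property every Kat\v{e}tov function has infinitely many realizations.

For countable $\Delta$, the space $\UU_\Delta$ is the unique countable $\Delta$-metric space with the extension property. We give $\Iso(\UU_\Delta)$ the permutation topology. Thus a subgroup is dense if and only if every isometry between finite subsets extends to one of its elements. The spaces $\UU$ and $\UU_1$ are the completions of $\QQ\UU=\UU_{\QQ_+}$ and $\UU_{\QQ\cap(0,1]}$. They have the extension property for $\Delta=(0,\infty)$ and $\Delta=(0,1]$, and their isometry groups carry the topology of pointwise convergence. In all these spaces, isometries between finite subsets extend to the whole space.

In the next two lemmas $U$ is a $\Delta$-metric space with the extension property. Facts of this kind are standard; compare \cite{EGLMM} \cite{FLMM}.

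\begin{lem}\label{connected}
For every $r\in\Delta$, the graph on $U$ joining points at distance $r$ is connected.
\end{lem}

\begin{proof}
Let $d(x,y)=s>0$ and choose $n\geq2$ with $nr\geq s$. Take a cycle with $n$ edges of length $r$ and one edge $\{x,y\}$ of length $s$. Its path metric, truncated at $D$, is a $\Delta$-metric extending these lengths. It embeds in $U$ over $\{x,y\}$.
\end{proof}

\begin{lem}\label{moving}
Suppose $|\Delta|\geq2$ and $1\neq g\in\Iso(U)$. Every Kat\v{e}tov function $f$ on a finite $Y\subseteq U$ extends to a Kat\v{e}tov function on a finite set, all of whose realizations are moved by $g$.
\end{lem}

\begin{proof}
Fix $r\in\Delta$ with $r<D$ and $r\leq f(y)$ for all $y\in Y$. Let $S(x)=\{z: d(x,z)=r\}$. We first note the following.
\begin{enumerate}
\item[($\dagger$)] Let $f'\geq r$ be a Kat\v{e}tov function on a finite set $Y'$. If $g$ fixes all but finitely many realizations of $f'$, and $x$ is a fixed realization, then $g$ fixes $S(x)\setminus Y'$ pointwise.
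\end{enumerate}
Indeed, suppose $z\in S(x)\setminus Y'$ and $gz\neq z$. Then $gz\in S(x)$. Extend the function $d(x,\cdot)$ from $Y'\cup\{gz\}$ to $z$ by (\ref{katetov}). The new value exceeds $r$. Some realization $x'$ of the extension is fixed by $g$, and then $d(x',z)=d(x',gz)=r$, a contradiction.

Suppose that $g$ fixes all realizations of $f$, and let $x_0$ be one of them. By ($\dagger$), $g$ fixes all but finitely many points of $S(x_0)$. Let $x_1\in S(x_0)$ be fixed. By ($\dagger$) with $Y'=\{x_0\}$, $g$ fixes $\{x_1\}\cup S(x_1)$ pointwise. By ($\dagger$) again, the set of $x$ such that $g$ fixes $\{x\}\cup S(x)$ pointwise is closed under steps of length $r$. Lemma~\ref{connected} gives $g=1$, a contradiction.

So some realization $x$ of $f$ has $s=d(x,gx)>0$. There is $z\notin\{x,gx\}$ with $d(x,z)\neq d(gx,z)$: use the distances $s$ and $\min\{2s,D\}$ if $s<D$, and the distances $r$ and $D$ if $s=D$. The function $d(x,\cdot)$ on $Y\cup\{z,g^{-1}z\}$ is as required.
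\end{proof}

\subsection{Mixed identities}
Write $\Gamma^*=\Gamma*\langle t\rangle$, where $t$ has infinite order. Each $\gamma\in\Gamma$ determines a retraction $\omega\mapsto\omega(\gamma)$ of $\Gamma^*$ onto $\Gamma$. Note that an MIF group is infinite and has trivial center.

\begin{lem}[Hull--Osin {\cite[Section 5]{HO}}]\label{mif}
If $\Gamma$ is MIF and $F\subseteq\Gamma^*$ is finite, then some retraction $\Gamma^*\to\Gamma$ is injective on $F$.
\end{lem}

\begin{proof}
A nontrivial normal subgroup of the free product $\Gamma^*$ has trivial centralizer, so any two such subgroups meet nontrivially. Hence some $\omega\neq1$ lies in the normal closure of $a^{-1}b$ for all distinct $a,b\in F$. Choose $\gamma$ with $\omega(\gamma)\neq1$.
\end{proof}

The Bass--Serre tree $T$ of $\Gamma^*$ has the cosets $g\Gamma$ as vertices. For each $g\in\Gamma^*$ it has one edge, joining $g\Gamma$ to $gt\Gamma$. The action of $\Gamma^*$ on the edges is free.

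\subsection{Invariant weighted graphs}
Fix a distance value set $\Delta$, and let a countable group $\Gamma$ act on a countable set $X$.

\begin{defn}
A {\it weighted $\Gamma$-graph} on $X$ is a $\Gamma$-invariant function $w$ with values in $\Delta$, defined on a union of finitely many orbits of two-element subsets of $X$, called {\it edges}. As in \cite{EG}, $w$ is {\it reduced} if the weight of each edge is at most the total weight of any path joining its ends. A set $A\subseteq X$ is {\it complete} if it is finite and nonempty and all its two-element subsets are edges.
\end{defn}

If $w$ is reduced, choose an element of $\Delta$ bounding all weights and truncate the path metric at this value. The result $d_w$ is an invariant $\Delta$-metric extending $w$. In particular, the orbit of any pair of distinct points can be added to the edges so that $w$ stays reduced.

We need two operations on weighted graphs. The first adds a free generator to the group. Let $p$ be a bijection between two finite, possibly empty, subsets of $X$. The induced $\Gamma^*$-set $\Gamma^*\times_\Gamma X$ is a disjoint union of copies $gX$ of $X$, one for each vertex $g\Gamma$ of $T$. Let $X^p$ be the $\Gamma^*$-set obtained from it by identifying $gtb$ with $gp(b)$ for all $g\in\Gamma^*$ and $b\in\dom p$. Along each edge of $T$ we have glued the two copies by a partial bijection. Since $T$ is a tree, the following hold.
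\begin{enumerate}
\item[(T1)] Each copy $gX$ embeds in $X^p$.
\item[(T2)] For $y\in X^p$, the vertices $g\Gamma$ with $y\in gX$ form a subtree $T_y$.
\item[(T3)] $X\cap tX=\ran p=t\dom p$.
\end{enumerate}

\begin{lem}\label{amalgam}
Let $w$ be a reduced weighted $\Gamma$-graph on $X$, and let $A\supseteq\ran p$ and $B\supseteq\dom p$ be complete. Let $\rho$ be a $\Delta$-metric on $A\cup tB\subseteq X^p$ with $\rho(a,a')=w(a,a')$ for distinct $a,a'\in A$ and $\rho(tb,tb')=w(b,b')$ for distinct $b,b'\in B$. Then the translates of $w$ and $\rho$ form a reduced weighted $\Gamma^*$-graph $w^*$ on $X^p$.
\end{lem}

\begin{proof}
Subdivide $T$. To the vertex $g\Gamma$ attach the set $gX$ with the translate of $d_w$. To the midpoint of the edge $g$ attach $g(A\cup tB)$ with the translate of $\rho$. By (T3), adjacent sets meet in a translate of $A$ or of $B$, on which their metrics agree. By (T2) and (T3), the sets containing a given point form a subtree.

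Enumerate the nodes of the subdivided tree so that each initial segment is connected. Each new set meets the union of the earlier ones exactly in its intersection with its earlier neighbor. By successive amalgamations of metric spaces we obtain a metric on $X^p$ extending all the given metrics. Hence $w^*$ is well defined and reduced.
\end{proof}

The second operation is passage to a quotient.

\begin{lem}\label{quotient}
For every reduced weighted $\Gamma$-graph $w$ on $X$ there is $m\geq2$ with the following property. Let $K\unlhd\Gamma$, and suppose that no two distinct points of a $K$-orbit are joined by a path with at most $m$ edges. Then the images of the edges, with the same weights, form a reduced weighted $\Gamma/K$-graph on the set $X/K$ of $K$-orbits.
\end{lem}

\begin{proof}
Choose $m\geq2$ such that $m-1$ bounds the ratio of any two weights. Suppose the images of at most $m$ edges form a closed walk. Translating these edges by elements of $K$, we obtain a walk in $X$, and it is closed by the hypothesis. For walks of length one and two this shows that no edge collapses and that the weights are well defined. A path lighter than the edge joining its ends has fewer than $m$ edges. Together with that edge it would lift to a closed walk in $X$, which is impossible since $w$ is reduced.
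\end{proof}

\section{The Urysohn Space}

In this section we prove Theorem~\ref{thm_U}. The necessity of the MIF condition is essentially in \cite{EGLMM}. We include the argument because we will use it again for $\GG$.

\begin{prop}\label{necessary}
Let $U$ be $\UU$ or $\UU_1$. Every dense subgroup of $\Iso(U)$ is MIF.
\end{prop}

\begin{proof}
Since $\omega(h)\neq1$ is an open condition on $h$, it is enough to prove that $\Iso(U)$ is MIF. We need only consider words
\begin{equation}\label{word}
\omega=g_nt^{e_n}\cdots g_1t^{e_1}g_0,
\end{equation}
where $n\geq1$, $e_i=\pm1$, and $g_i\neq1$ whenever $1\leq i<n$ and $e_{i+1}=-e_i$.

Fix $x\in U$, and let $y_0=g_0x$ and $p_0=\emptyset$. We construct increasing finite partial isometries $p_i$ and points $x_i=p_i^{e_i}(y_{i-1})$ and $y_i=g_ix_i$, such that $y_i\notin\dom p_i^{e_{i+1}}$ for $i<n$. At step $i$ the set
$$C=\{x,y_0,x_1,y_1,\dots,x_{i-1},y_{i-1}\}$$
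contains the domain and the range of $p_{i-1}$. The possible images of $y_{i-1}$ under an extension of $p_{i-1}^{e_i}$ are the realizations of a Kat\v{e}tov function. By Lemma~\ref{moving} we can choose such an image $x_i\notin C\cup g_i^{-1}C$, with $g_ix_i\neq x_i$ if $g_i\neq1$. This defines $p_i$, and $y_i\notin C$. Now $\dom p_i^{e_i}\subseteq C$ and $\dom p_i^{-e_i}\subseteq C\cup\{x_i\}$, so the induction continues.

If $h\in\Iso(U)$ extends $p_n$, then $\omega(h)x=y_n\neq x$.
\end{proof}

For the converse, the group itself will be the space.

\begin{prop}\label{metric}
Let $\Gamma$ be a countable MIF group and $\Delta$ a countable distance value set. There is a left-invariant $\Delta$-metric $d$ on $\Gamma$ with the following property. For all finite nonempty $A,B\subseteq\Gamma$ and every $\Delta$-metric $\rho$ on the disjoint union $A\sqcup B$ which agrees with $d$ on $A$ and on $B$, there is $\gamma\in\Gamma$ such that
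$$d(a,\gamma b)=\rho(a,b)\qquad(a\in A,\ b\in B).$$
\end{prop}

\begin{proof}
Let $w$ be a reduced weighted $\Gamma$-graph on $X=\Gamma$. Let $A$ and $B$ be complete, and let $\rho$ be a $\Delta$-metric on $A\sqcup B$ extending their weights. Lemma~\ref{amalgam} with $p=\emptyset$ gives a reduced weighted $\Gamma^*$-graph $w^*$ on $X^p=\Gamma^*$ with $w^*(a,tb)=\rho(a,b)$. Let $m$ be given by Lemma~\ref{quotient} for $w^*$.

The graph $w^*$ is locally finite. By Lemma~\ref{mif}, some retraction $\pi:\Gamma^*\to\Gamma$ is injective on the set of points within $m$ edges of $1$. Then $\ker\pi$ satisfies the hypothesis of Lemma~\ref{quotient}. We obtain a reduced weighted $\Gamma$-graph $w'\supseteq w$ on $\Gamma$ with $w'(a,\pi(t)b)=\rho(a,b)$ for all $a\in A$ and $b\in B$.

Now list all pairs of distinct elements of $\Gamma$ and all triples $(A,B,\rho)$, each infinitely often. Start with no edges. When a pair is listed, make it an edge. When a triple is listed and the above construction applies to it, pass from $w$ to $w'$. The union of the resulting weight functions is the required metric.
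\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_U}]
By Proposition~\ref{necessary}, each of (ii) and (iii) implies (i). Assume (i), and apply Proposition~\ref{metric} with $\Delta=\QQ_+$ or $\Delta=\QQ\cap(0,1]$. Taking $B=\{1\}$ shows that $(\Gamma,d)$ has the extension property. So its completion $U$ is $\UU$ or $\UU_1$, and left translation embeds $\Gamma$ in $\Iso(U)$.

Let $h\in\Iso(U)$, let $B\subseteq\Gamma$ be finite and nonempty, and let $\epsilon>0$ be rational. For $b\in B$ choose $a_b\in\Gamma$ with $d(a_b,hb)<\epsilon$, and let $A=\{a_b:b\in B\}$. Since $|d(a_b,a_c)-d(b,c)|<2\epsilon$ for $b,c\in B$, the formula
$$\rho(a,b)=\min\big\{D,\ \min_{c\in B}(d(a,a_c)+\epsilon+d(c,b))\big\}$$
extends the metrics of $A$ and $B$ to a $\Delta$-metric on $A\sqcup B$. The corresponding $\gamma$ satisfies $d(a_b,\gamma b)\leq\epsilon$, and hence $d(hb,\gamma b)<2\epsilon$, for all $b\in B$. As $\Gamma$ is dense in $U$, it is dense in $\Iso(U)$.
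\end{proof}

\section{The Gurarij Space}

All normed spaces are real. A linear map $f$ is {\it $\epsilon$-isometric} if $(1+\epsilon)^{-1}\|x\|\leq\|fx\|\leq(1+\epsilon)\|x\|$ for all $x$. The Gurarij space $\GG$ is a separable Banach space such that, for all finite-dimensional $A\subseteq B$ and all $\epsilon>0$, each isometric embedding $A\to\GG$ extends to an $\epsilon$-isometric embedding $B\to\GG$. It is unique up to isometry \cite{L} and contains every separable Banach space isometrically. Its group $\Iso(\GG)$ of surjective linear isometries carries the strong operator topology.

\subsection{Mixed identities in $\Iso(\GG)$}
Kubi\'s--Solecki \cite{KS} proved that for every $\epsilon>0$ there is $\delta>0$ such that each $\delta$-isometric map from a finite-dimensional subspace of $\GG$ into $\GG$ is within $\epsilon$ of the restriction of an element of $\Iso(\GG)$.

Let $V$ be an ultrapower of $\GG$ by a nonprincipal ultrafilter on $\mathbb{N}$. Applying this theorem coordinatewise, we see that every linear isometry between finite-dimensional subspaces of $V$ extends to an ultraproduct of elements of $\Iso(\GG)$. Since $V$ contains all finite-dimensional spaces, it has the exact extension property: for finite-dimensional $A\subseteq B$, each isometric embedding $A\to V$ extends to an isometric embedding $B\to V$.

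\begin{lem}\label{linearmoving}
Let $E\subseteq W$ be finite-dimensional subspaces of $V$, let $x\in V\setminus E$, and let $g$ be a surjective linear isometry of $V$. There is $x'\notin W$ such that $\|e+x'\|=\|e+x\|$ for all $e\in E$. If $g\neq\pm1$, we can also arrange that $x'$ and $gx'$ are linearly independent modulo $W$.
\end{lem}

\begin{proof}
Suppose first that $g\neq\pm1$. Then there is $u$ such that $u$ and $gu$ are linearly independent. Put $F=W+\RR x+\RR gx$ and $F'=F+g^{-1}F+\RR u+\RR gu$. Choose a functional $\varphi$ on $F'$ with $\|\varphi\|\leq\frac12$, $\varphi(u)>0$ and $\varphi(gu)=0$. By the extension property there is $z\in V\setminus F'$ with
$$\|f+cz\|=\max\{\|f\|,|\varphi(f)+c|\}\qquad(f\in F',\ c\in\RR).$$
For large $c$ we have $\|u+cz\|=c+\varphi(u)$ and $\|gu\pm cz\|=c$. Hence $gz\neq\pm z$, and so $z$ and $gz$ are linearly independent.

For $f\in F$ and $|c|\leq\frac12\|f\|$ we have $\|f+cz\|=\|f+c\,gz\|=\|f\|$. By convexity, if $v\in\RR z+\RR gz$ and $0\neq f\in F$, then $\|f+cv\|\leq\|f\|$ for small $c>0$. This fails for $f=v$, so $(\RR z+\RR gz)\cap F=\{0\}$. Thus $x'=x+cz$ works for $c=\frac12\operatorname{dist}(x,E)$.

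If $g=\pm1$, use the same construction with $u=0$ and $\varphi=0$.
\end{proof}

\begin{prop}\label{Gnecessary}
If $\Gamma\leq\Iso(\GG)$ is dense, then $Z(\Gamma)=\Gamma\cap\{\pm1\}$ and $\Gamma/Z(\Gamma)$ is MIF.
\end{prop}

\begin{proof}
Let $\omega$ be a word as in (\ref{word}) with coefficients in $\Gamma$, where now $g_i\neq\pm1$ whenever $1\leq i<n$ and $e_{i+1}=-e_i$. We run the construction from Proposition~\ref{necessary} in $V$, with $x\neq0$, with linear partial isometries $p_i$, and with $C$ replaced by its linear span.

At step $i$, the extension property gives a possible image of $y_{i-1}$ outside $E=\ran p_{i-1}^{e_i}$. Apply Lemma~\ref{linearmoving} to it, with $W=C+g_i^{-1}C$ and $g=g_i$, to obtain $x_i$. Then $y_i\notin C$, and $y_i\notin C+\RR x_i$ if $g_i\neq\pm1$. So the induction continues, and it ends with $y_n\notin\RR x$.

Extend $p_n$ to an ultraproduct of isometries $h_j\in\Iso(\GG)$. Then $\omega(h_j)\neq\pm1$ for some $j$. By density, $\omega(\gamma)\neq\pm1$ for some $\gamma\in\Gamma$. Thus $\Gamma/(\Gamma\cap\{\pm1\})$ is MIF. In particular its center is trivial, which identifies $Z(\Gamma)$.
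\end{proof}

\subsection{Invariant seminorms}
Fix a countable group $\Gamma$ whose center $Z$ has at most two elements, and suppose $\Gamma/Z$ is MIF. Let $\sigma:Z\to\{\pm1\}$ be the injective homomorphism. Let $\Gamma'$ be the quotient of $\Gamma^*$ in which $t$ is made to commute with $Z$. Then $\Gamma'/Z=(\Gamma/Z)^*$, and each $\gamma\in\Gamma$ gives a retraction $\Gamma'\to\Gamma$ sending $t$ to $\gamma$.

For a set $F$, let $\RR F$ be the vector space with basis $F$, and let $\|\cdot\|_1$ be its $\ell_1$-norm. We identify linear functionals on $\RR F$ with functions on $F$. Let $\mathcal{N}(\Gamma)$ be the set of all left-invariant seminorms $N$ on the group algebra $\RR\Gamma$ such that
$$N(1)=1\quad\mbox{and}\quad N(z-\sigma(z)1)=0\ \mbox{ for } z\in Z.$$
Under pointwise convergence this is a compact metrizable convex set. Define $\mathcal{N}(\Gamma')$ in the same way. A functional $\Psi$ dominated by such a seminorm satisfies
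\begin{equation}\label{twisted}
|\Psi(g)|\leq1\quad\mbox{and}\quad\Psi(zg)=\sigma(z)\Psi(g)
\end{equation}
for all group elements $g$ and all $z\in Z$. The supremum of all functionals on $\RR\Gamma$ satisfying (\ref{twisted}) is an element $N_0\in\mathcal{N}(\Gamma)$, and $N_0(g-1)=2$ for all $g\neq1$.

For finite $F\subseteq\Gamma$, an {\it amalgam of $N$ over $F$} is a seminorm $\rho$ on $\RR F\oplus\RR F$ with $\rho(a,0)=\rho(0,a)=N(a)$ for all $a\in\RR F$.

\begin{lem}\label{linearamalgam}
If $N\in\mathcal{N}(\Gamma)$ and $\rho$ is an amalgam of $N$ over $F$, then $N$ extends to some $N^*\in\mathcal{N}(\Gamma')$ with $N^*(a+tb)=\rho(a,b)$ for all $a,b\in\RR F$.
\end{lem}

\begin{proof}
Call a functional $\Psi$ on $\RR\Gamma'$ {\it admissible} if
$$\Psi(gv)\leq N(v)\quad\mbox{and}\quad\Psi(g(a+tb))\leq\rho(a,b)$$
for all $g\in\Gamma'$, $v\in\RR\Gamma$ and $a,b\in\RR F$. Consider the Bass--Serre tree of $\Gamma'/Z$. The first condition depends only on the vertex $g\Gamma$. It implies (\ref{twisted}), and then the second condition depends only on the edge $gZ$.

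The space $\RR\Gamma'$ is the direct sum of the spaces $\RR(g\Gamma)$ over the vertices. Suppose $\Psi$ has been defined at one end of an edge and satisfies the first condition there. By the Hahn--Banach theorem, its restriction to the relevant copy of $\RR F$ extends to the copy of $\RR F\oplus\RR F$ belonging to that edge, dominated by $\rho$. On the other summand this extension is dominated by $N$. So it extends to the space at the other end of the edge, subject to the first condition.

Proceeding outwards along the tree, we extend any functional on $\RR\Gamma$ dominated by $N$, or any functional on $\RR F\oplus t\RR F$ dominated by $\rho$, to an admissible functional. Hence the supremum $N^*$ of all admissible functionals is as required.
\end{proof}

The next lemma takes the place of Lemma~\ref{quotient}.

\begin{lem}\label{cutoff}
Let $N^*\in\mathcal{N}(\Gamma')$, let $S\subseteq\Gamma'$ be finite, and let $R$ be a positive integer. There are a retraction $\pi:\Gamma'\to\Gamma$ and $N'\in\mathcal{N}(\Gamma)$ such that
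$$|N'(\pi v)-N^*(v)|\leq\|v\|_1/R\qquad(v\in\RR S).$$
\end{lem}

\begin{proof}
For $g\in\Gamma'$, let $|g|\leq\infty$ be the word length of $gZ$ with respect to the image of $S\cup S^{-1}$ in $\Gamma'/Z$. Put $\chi(g)=\max\{0,1-|g|/R\}$ and $B=\{g:|g|\leq R+1\}$. By Lemma~\ref{mif} for $\Gamma/Z$, there is a retraction $\pi$ whose induced map is injective on $B/Z$. As $\pi$ is the identity on $Z$, it is injective on $B$.

For each functional $\Psi\leq N^*$, define a function $\Phi_\Psi$ on $\Gamma$ by
$$\Phi_\Psi(\pi g)=\chi(g)\Psi(g)\ \mbox{ for } g\in B,\qquad \Phi_\Psi=0\ \mbox{ outside }\pi(B).$$
It satisfies (\ref{twisted}), and $\Phi_\Psi(1)=\Psi(1)$. Therefore
$$N'(u)=\sup\{\Phi_\Psi(hu):\Psi\leq N^*,\ h\in\Gamma\}$$
defines an element of $\mathcal{N}(\Gamma)$.

Let $v=\sum_{s\in S}v_ss$. If $|g|\leq R$, then $gS\subseteq B$, and $|\chi(gs)-\chi(g)|\leq1/R$ for $s\in S$. Hence
\begin{equation}\label{error}
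|\Phi_\Psi(\pi(gv))-\chi(g)\Psi(gv)|=\Big|\sum_{s\in S}v_s(\chi(gs)-\chi(g))\Psi(gs)\Big|\leq\|v\|_1/R.
\end{equation}
Taking $g=1$ gives $N'(\pi v)\geq N^*(v)-\|v\|_1/R$. For the other inequality, suppose $\Phi_\Psi(h\,\pi v)\neq0$. Then $h\pi(s)=\pi(g_0)$ for some $s\in S$ and some $g_0$ with $|g_0|<R$. So $h=\pi(g)$, where $g=g_0s^{-1}$ has $|g|\leq R$. By (\ref{error}) and the invariance of $N^*$, we get $\Phi_\Psi(h\,\pi v)\leq N^*(v)+\|v\|_1/R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_G}]
Necessity is Proposition~\ref{Gnecessary}. For sufficiency we keep the above notation. For finite $F\subseteq\Gamma$, let $\mathcal{S}_F$ be the compact metrizable space of seminorms on $\RR F\oplus\RR F$ bounded by the $\ell_1$-norm. For $N\in\mathcal{N}(\Gamma)$ and $\gamma\in\Gamma$, define $N_\gamma\in\mathcal{S}_F$ by $N_\gamma(a,b)=N(a+\gamma b)$. For $O$ in a fixed countable base of $\mathcal{S}_F$, the set
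$$W_{F,O}=\{N\in\mathcal{N}(\Gamma):N_\gamma\in O\mbox{ for some }\gamma\in\Gamma\}$$
is open, so its boundary is nowhere dense. For $g\neq1$ the open set $\{N:N(g-1)>0\}$ is dense, as convex combinations with $N_0$ show. By the Baire category theorem we can fix $N$ which lies in none of these boundaries and has $N(g-1)>0$ for all $g\neq1$.

Let $\rho\in O$ be an amalgam of $N$ over $F$. Apply Lemma~\ref{linearamalgam}. Then apply Lemma~\ref{cutoff}, with $R$ large and with $S$ containing $F\cup tF$ and any prescribed finite subset of $\Gamma$. We obtain $N'$ arbitrarily close to $N$ with $N'_{\pi(t)}\in O$. Thus $N$ is in the closure of $W_{F,O}$, and hence in $W_{F,O}$. This shows that every amalgam of $N$ is a limit of seminorms $N_\gamma$.

Let $E$ be the completion of $\RR\Gamma/\ker N$. It is a separable Banach space on which $\Gamma$ acts faithfully by linear isometries. Exhausting $\Gamma$ by finite sets $F$, we obtain the following.
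\begin{enumerate}
\item[($*$)] For any two linear isometric embeddings $i,j$ of $E$ into a normed space, there are $\gamma_n\in\Gamma$ with $\|a+\gamma_nb\|\to\|ia+jb\|$ for all $a,b\in E$.
\end{enumerate}
Let $h$ be a surjective linear isometry of $E$. Taking $i=1$, $j=h$ and $a=-hb$ in ($*$) gives $\gamma_nb\to hb$ for all $b$. So $\Gamma$ is dense in $\Iso(E)$.

It remains to show that $E$ is the Gurarij space. Let $A\subseteq E$ be finite-dimensional, and first let $B=A\oplus\RR x$ be a normed extension of $A$ with $\|x\|=1$. Fix a unit vector $e\in E$. Amalgamate $E$ with $B$ over $A$. Then amalgamate the result with a second copy of $E$, identifying $x$ with $e$. Applying ($*$) to the two copies of $E$, we get $\|a+c\gamma_ne\|\to\|a+cx\|$ for all $a\in A$ and $c\in\RR$. The convergence is uniform on the unit sphere of $B$. So for large $n$ the map $a+cx\mapsto a+c\gamma_ne$ is $\epsilon$-isometric.

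The general case follows by induction on $\dim B/A$. Indeed, if $B_0\subseteq B$ has codimension one and $f:B_0\to E$ is $\delta$-isometric, then
$$\|b\|'=\inf_{b_0\in B_0}\big(\|fb_0\|+(1+\delta)\|b-b_0\|\big)$$
is a norm on $B$ within a factor $1+\delta$ of the given one. For this norm $f$ is isometric, and the previous paragraph applies.
\end{proof}

\section{Dense Locally Finite Subgroups}

\subsection{Two questions of Etedadialiabadi and Gao}

\begin{cor}
Each of $\Iso(\GG)$, $\Iso(\UU)$ and $\Iso(\UU_1)$ has a dense subgroup isomorphic to Hall's universal group, and a dense locally finite $p$-subgroup for every prime $p$.
\end{cor}

\begin{proof}
By Theorems~\ref{thm_U} and \ref{thm_G} we only have to check the MIF condition. Let $K$ be a finite subgroup of Hall's group and $1\neq\omega\in K^*$. As $K^*$ is residually finite, it has a finite quotient in which $K$ embeds and $\omega$ survives. This quotient embeds in Hall's group over $K$. So Hall's group is MIF.

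If $K$ is a finite $p$-group, then $K^*$ has a free normal subgroup of index $|K|$, and so it is residually a finite $p$-group. Let $K_1$ have order $p$. Let $K_{n+1}\supseteq K_n$ be a finite $p$-quotient of $K_n^*$ in which the ball of radius $n$ for the generating set $K_n\cup\{t^{\pm1}\}$ embeds. Then $\bigcup_nK_n$ is a locally finite MIF $p$-group.
\end{proof}

For Hall's group and $\Iso(\UU)$ this recovers the theorem of \cite{EGLMM}. The obstruction for the Hilbert cube is the familiar one of a trapping region.

\begin{prop}\label{cube}
The elements of finite order are not dense in the homeomorphism group of $[0,1]^{\mathbb{N}}$. In particular, this group has no dense locally finite subgroup.
\end{prop}

\begin{proof}
Let $C=\{x:x_1\leq\frac12\}$. The set of $h$ with $h(C)\subseteq\{x:x_1<\frac12\}$ is open, and it contains the map which squares the first coordinate. Every such $h$ has $h^n(C)\subsetneq C$ for all $n\geq1$.
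\end{proof}

\subsection{Omnigenous groups}
Let $\Delta$ be as in Theorem~\ref{thm_omni}, and let $G$ be a finite subgroup of $\Iso(\UU_\Delta)$. For a point $x$ and $g\in G$, put $\ell_x(g)=d(x,gx)$. The extension property lets us prescribe the distances from a new point $x$ to earlier orbits, but not the function $\ell_x$. The next lemma gives us enough control over it.

\begin{lem}\label{colour}
There are a Kat\v{e}tov function $f$ on a finite nonempty $G$-invariant set $Y$ and a function $\ell$ on $G$, positive on $G\setminus\{1\}$, such that every Kat\v{e}tov extension of $f$ to a finite set has a realization $x$ with $\ell_x=\ell$.
\end{lem}

\begin{proof}
By (\ref{katetov}) we may always enlarge the domain of $f$ to a $G$-invariant set. Applying Lemma~\ref{moving} once for each $g\neq1$, we find $f$, on a nonempty invariant set $Y$, whose realizations all have trivial stabilizer in $G$. We claim that, after extending $f$, only finitely many functions $\ell_x$ occur among its realizations.

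For $y\in Y$ we have $\ell_x(g)\leq f(y)+f(g^{-1}y)$. This proves the claim when bounded subsets of $\Delta$ are finite. Suppose $\Delta$ is $\QQ_+$ or $\QQ\cap(0,1]$. Choose a realization $x$ for which the set $G_0=\{g\neq1:\ell_x(g)<D\}$ is maximal. For $g\in G_0$ choose $u_g,v_g\notin Gx$ with
$$d(x,u_g)=d(u_g,gx)=\tfrac12\ell_x(g)\quad\mbox{and}\quad d(v_g,gx)=d(v_g,x)+\ell_x(g).$$
Add the orbits of these points to $Y$, and extend $f$ by the distances from $x$. If $x'$ realizes the extension, then $gx'$ and $gx$ have the same distances to the points of $Y$. So for $g\in G_0$,
$$\ell_x(g)=d(v_g,gx')-d(v_g,x')\leq\ell_{x'}(g)\leq d(x',u_g)+d(u_g,gx')=\ell_x(g).$$
For the other $g\neq1$, maximality gives $\ell_{x'}(g)=D=\ell_x(g)$. This proves the claim.

If none of these finitely many functions were as required for any extension of $f$, we could exclude them one after another by extending $f$. The final extension would have no realization, which is absurd.
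\end{proof}

\begin{lem}\label{twins}
Let $\ell$ be as in Lemma~\ref{colour}. There are $r\in\Delta$ and points $x_1,x_2,\dots$ such that $d(x_i,x_j)=r$ for $i\neq j$, and $d(x_i,gx_j)=\ell(g)$ for all $i,j$ and all $g\in G\setminus\{1\}$.
\end{lem}

\begin{proof}
Let $x_1$ realize $f$ with $\ell_{x_1}=\ell$. Note that $\ell(g)=\ell(g^{-1})$. Let $r$ be the least distance from $x_1$ to another point of $Y\cup Gx_1$.

Suppose $x_1,\dots,x_n$ realize $f$ and satisfy the conclusion. Extend $f$ to $Y\cup Gx_1\cup\dots\cup Gx_n$ by the value $r$ at each $x_j$ and the value $\ell(g)$ at $gx_j$ for $g\neq1$. Outside $\{x_1,\dots,x_n\}$ this function is at least $r$ and agrees with $d(x_j,\cdot)$ for every $j$. So it is a Kat\v{e}tov function. Let $x_{n+1}$ be a realization with $\ell_{x_{n+1}}=\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_omni}]
Every countable omnigenous group embeds densely in $\Iso(\UU_\Delta)$ by \cite{EGLMM}. Conversely, let $\Gamma\leq\Iso(\UU_\Delta)$ be dense and locally finite, let $G\leq\Gamma$ be finite, and let $L\geq G$ be a finite group.

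Take $|L|$ of the points from Lemma~\ref{twins} and index them as $x_m$ for $m\in L$. The points $hx_m$, for $h\in G$ and $m\in L$, are distinct. Let $A$ be the set of these points. The distance between distinct points $hx_m$ and $h'x_{m'}$ is $r$ if $h=h'$, and is $\ell(h^{-1}h')$ otherwise. Hence
$$(l,g)\cdot hx_m=gh\,x_{(gh)^{-1}lhm}$$
defines a faithful isometric action of $L\times G$ on $A$. For $g\in G$, the element $(g,g)$ acts on $A$ as $g$ does.

By density, each element of $L\times G$ extends to an element of $\Gamma$. These extensions together with $G$ generate a finite group $K$. Restriction to $A$ maps $K$ onto $L\times G$ and sends $g\in G$ to $(g,g)$. Composing with the projection to $L$, we get an epimorphism $K\to L$ which is the identity on $G$.
\end{proof}

\section{Rigid Dense Subgroups}

In this section we build a dense subgroup of $\Iso(\UU_\Delta)$ with so few subgroups that its action can be read off from the abstract group. Throughout, $\Delta$ is a countable distance value set. If $g$ acts on a set, $\Per(g)$ denotes the set of points with finite $\langle g\rangle$-orbit.

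\subsection{Quotients of hyperbolic groups}

\begin{thm}[Minasyan \cite{M1} \cite{M2}]\label{minasyan}
Let $\Gamma$ be a torsion-free noncyclic hyperbolic group with quasiconvex subgroups $H_1,\dots,H_k$. Let $Q$ be a finite union of sets of the form $g_0H_{i_1}g_1\cdots H_{i_n}g_n$. Let $S\leq\Gamma$ be a noncyclic subgroup such that $S\cap gH_ig^{-1}$ has infinite index in $S$ for all $g$ and $i$. Then there is an epimorphism $\phi$ of $\Gamma$ onto a torsion-free noncyclic hyperbolic group such that
\begin{enumerate}
\item[(i)] $\phi(S)=\phi(\Gamma)$;
\item[(ii)] $\phi$ is injective on $Q$ and maps quasiconvex subsets of $Q$ to quasiconvex sets;
\item[(iii)] elements of $Q$ with conjugate images are conjugate in $\Gamma$;
\item[(iv)] for $q\in Q$, the centralizer of $\phi(q)$ is the image of the centralizer of $q$.
\end{enumerate}
\end{thm}

This is the torsion-free case of \cite[Theorem 1]{M2}. The hypothesis there is that $Q$ is quasiconvex and that $S\not\subseteq F_1Q^{-1}QF_2$ for all finite $F_1,F_2$. It holds because finite unions of products of the above form are quasiconvex, and a subgroup contained in such a union is virtually contained in a conjugate of some $H_i$ \cite{M1}.

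\begin{defn}
A {\it stage} is a triple $(\Gamma,X,w)$, where $\Gamma$ is a torsion-free noncyclic hyperbolic group, $X$ is an infinite transitive $\Gamma$-set with quasiconvex point stabilizers, and $w$ is a reduced weighted $\Gamma$-graph on $X$. A {\it morphism} of stages consists of a group homomorphism and an equivariant map of the sets, both denoted by $\phi$, sending edges to edges of the same weight. It {\it respects} $g\in\Gamma$ if $\phi(g)\neq1$ and $\Per(\phi(g))=\phi(\Per(g))$.
\end{defn}

In a stage we fix a point $x_0\in X$ and write $H$ for its stabilizer. Note that $\Per(g)$ is finite for every $g\neq1$. Indeed, the cosets $aH$ are uniformly quasiconvex. If $ax_0\in\Per(g)$, then the limit set of $aH$ contains both boundary fixed points of $g$. So $aH$ meets a ball about $1$ whose radius does not depend on $a$.

\begin{lem}\label{stagequotient}
Let $(\Gamma,X,w)$ be a stage, let $P\subseteq\Gamma\setminus\{1\}$ be finite, and let $S\leq\Gamma$ be a noncyclic subgroup with no finite orbit in $X$. There is a morphism $\phi$ onto a stage $(\Gamma_1,X_1,w_1)$ which respects all elements of $P$ and satisfies $\phi(S)=\Gamma_1$.
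\end{lem}

\begin{proof}
We may assume that $P$ contains some element $g_0$. Choose a finite $F\subseteq\Gamma$ with $1\in F$, such that $|Fx_0|>|\Per(g_0)|$ and every neighbor of $x_0$ lies in $HFx_0$. Let $m$ be given by Lemma~\ref{quotient}, and put
$$Q=(HF)^mH\cup\bigcup_{g\in P}\langle g\rangle.$$
Cyclic subgroups are quasiconvex. The group $S$ is not virtually cyclic, since it is torsion-free and noncyclic. So Theorem~\ref{minasyan} applies and gives $\phi:\Gamma\to\Gamma_1$. Let $X_1=X/\ker\phi=\Gamma_1/\phi(H)$. By (ii), $\phi(H)$ is quasiconvex.

A point within $m$ edges of $x_0$ has the form $qx_0$ with $q\in Q$. If $\phi(qx_0)=\phi(x_0)$, then $\phi(q)\in\phi(H)$, and so $q\in H$ by (ii). By transitivity the hypothesis of Lemma~\ref{quotient} holds, and that lemma provides $w_1$.

Let $g\in P$. By (ii), $\phi(g)\neq1$. Suppose $\phi(g)^n$ fixes $\phi(ax_0)$, where $n\geq1$. Then $\phi(a^{-1}g^na)=\phi(h)$ for some $h\in H$. By (iii), $b^{-1}g^nb=h$ for some $b\in\Gamma$. Now $\phi(ab^{-1})$ centralizes $\phi(g^n)$, so by (iv) we have $\phi(a)=\phi(cb)$ for some $c$ centralizing $g^n$. The point $cbx_0$ is fixed by $g^n$ and maps to $\phi(ax_0)$. Thus $\phi$ respects $g$.

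Finally, $\phi$ is injective on $Fx_0$ by (ii). So some point of $X_1$ lies outside $\Per(\phi(g_0))$, and $X_1$ is infinite.
\end{proof}

\begin{lem}\label{stageamalgam}
Let $(\Gamma,X,w)$ be a stage, and let $X^p$ and $w^*$ be as in Lemma~\ref{amalgam}. Then $(\Gamma^*,X^p,w^*)$ is a stage, and $\Gamma$ acts freely on $X^p\setminus X$.
\end{lem}

\begin{proof}
Suppose $g\in\Gamma$ fixes $y\in X^p\setminus X$. Then $g$ fixes the vertex $\Gamma$ of $T$ and preserves the subtree $T_y$, which does not contain this vertex. So $g$ fixes an edge, and $g=1$.

The group $\Gamma^*$ is torsion-free, noncyclic and hyperbolic, and it acts transitively on $X^p$. It remains to show that the stabilizer $H^*$ of $x_0$ is quasiconvex. Let $C=\{x_0\}\cup\dom p\cup\ran p$. There is a finite $C'\subseteq X$ with the following property: if $g\in\Gamma$ and both $c$ and $g^{-1}c$ lie in $C$, then $v^{-1}c\in C'$ for every prefix $v$ of a geodesic word for $g$. To see this, fix $a\in\Gamma$ with $c=ax_0$. Both $1$ and $g$ are at bounded distance from $aH$. By quasiconvexity, so is $v$.

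Generate $\Gamma^*$ by $t$ and the generators of $\Gamma$. Let $g_0t^{e_1}g_1\cdots t^{e_n}g_n$ be a geodesic word for $h\in H^*$, where $e_i=\pm1$ and the $g_i$ are geodesic words in $\Gamma$. Let $u_i$ be the prefix preceding $g_i$. The vertices $u_i\Gamma$ form the geodesic in $T$ from $\Gamma$ to $h\Gamma$. Since $x_0\in X\cap hX$, (T2) gives $x_0\in u_iX$ for all $i$. By (T3), both $u_i^{-1}x_0$ and $g_i^{-1}u_i^{-1}x_0$ lie in $C$. Hence $u^{-1}x_0\in C'$ for every prefix $u$ of the word. So all prefixes are at bounded distance from $H^*$.
\end{proof}

In particular, the inclusion of $(\Gamma,X,w)$ in $(\Gamma^*,X^p,w^*)$ respects all nontrivial elements, and $\Gamma$ has no finite orbit in $X^p$.

\subsection{The limit group}

\begin{thm}\label{limit}
The group $\Iso(\UU_\Delta)$ has a $2$-generated dense subgroup $\Gamma$ such that every proper nonabelian subgroup of $\Gamma$ preserves a finite nonempty subset of $\UU_\Delta$.
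\end{thm}

\begin{proof}
We construct stages $(\Gamma_n,X_n,w_n)$ and surjective morphisms from each stage to the next. Let $\Gamma_0=X_0$ be the free group of rank two, with no edges. Its elements serve as names for the elements and the points of all stages. We require the $n$-th morphism to respect the nontrivial elements of $\Gamma_n$ represented by the first $n$ names.

Using names, list each of the following countably many tasks infinitely often. At step $n$ we carry out the $n$-th task if it makes sense in the current stage, and otherwise we do nothing.
\begin{enumerate}
\item Given two distinct points, make them an edge.
\item Given a weight-preserving bijection $p$ between complete sets, extend it to a group element.
\item Given a Kat\v{e}tov function $f$ on a complete set $A$, realize it.
\item Given finitely many elements generating a noncyclic subgroup $S$ with no finite orbit, make $S$ the whole group.
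\end{enumerate}
For (1) use $d_{w_n}$, and for (4) use Lemma~\ref{stagequotient}. For (2) apply Lemma~\ref{amalgam} with $A=\ran p$ and $B=\dom p$, so that $t$ extends $p$. For (3) apply it with $p=\emptyset$, $B=\{x_0\}$ and $\rho(a,tx_0)=f(a)$. In these two cases Lemma~\ref{stageamalgam} lets us apply Lemma~\ref{stagequotient} to the new stage with $S=\Gamma_n$. The composite morphism is surjective and respects the required elements.

Let $\Gamma$ and $X$ be the direct limits. By (1), the weights define an invariant $\Delta$-metric on $X$. Each finite nonempty subset of $X$ is, for all large $n$, the isometric image of a complete subset of $X_n$ with a fixed set of names. So by (3) we have $X\cong\UU_\Delta$, and by (2) the image of $\Gamma$ in $\Iso(X)$ is dense.

Let $1\neq g\in\Gamma$. A name for $g$ is respected from some stage $n$ on, and every point of $\Per(g)$ is already periodic at a finite stage. Thus $\Per(g)$ is the image of the corresponding finite subset of $X_n$. In particular, the action is faithful. By (4), every finitely generated subgroup of $\Gamma$ is cyclic, or has a finite orbit, or equals $\Gamma$, because each of these properties passes to the limit.

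Let $L<\Gamma$ be proper and nonabelian. For a finitely generated nonabelian $S\leq L$, let $A_S$ be the set of points with finite $S$-orbit. It is nonempty and $S$-invariant. It is also finite, since it lies in $\Per(g)$ for $1\neq g\in S$. Choose $S$ with $|A_S|$ minimal. Then $A_S=A_{\langle S,l\rangle}$ for every $l\in L$, so $L$ preserves $A_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_rigid}]
Let $\Gamma$ be given by Theorem~\ref{limit}, and let it act on $\UU_\Lambda$ through $\psi$. By density, $\Gamma$ is transitive on the ordered pairs at any given distance. By Lemma~\ref{connected} the action is primitive, so the stabilizer $L$ of a point $y\in\UU_\Lambda$ is a maximal subgroup. It is nonabelian, because it induces all permutations of three points which form an equidistant set with $y$.

Hence $L$ preserves a finite nonempty $A\subseteq\UU_\Delta$, and by maximality it is the setwise stabilizer of $A$. So $\gamma A\mapsto\psi(\gamma)y$ is an equivariant bijection from the set of translates of $A$ onto $\UU_\Lambda$.

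Suppose $|A|\geq2$. By the extension property and density, for each $a\in A$ there are translates $A_a$ and $A_a'$ of $A$, both different from $A$, with $A_a\cap A_a'=\{a\}$. They correspond to finitely many points of $\UU_\Lambda\setminus\{y\}$. By the extension property of $\UU_\Lambda$ and density, some $\psi(\gamma)$ fixes these points and moves $y$. But then $\gamma$ fixes every $a\in A$, so $\gamma\in L$, a contradiction.

Thus $|A|=1$, and we have the bijection $\theta$. The last assertion follows by taking closures in the symmetric group.
\end{proof}

\subsection{Transitivity degree}

\begin{proof}[Proof of Theorem~\ref{thm_td}]
We repeat the construction with $(k+1)$-element sets as edges, with weights in $\{0,1\}$, and with no reducedness condition. Two points are neighbors if they lie in a common edge. A finite set is complete if it has more than $k$ points and all its $(k+1)$-element subsets are edges. Morphisms are then injective on complete sets. The metric was used in three facts about weighted graphs, and each of them has an immediate analogue.

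First, an invariant weight function extends invariantly to all $(k+1)$-element sets by the value $0$. Second, in Lemma~\ref{amalgam} we replace amalgamation of metric spaces by free amalgamation of hypergraphs. Third, Lemma~\ref{quotient} holds with $m=2$. Indeed, the quotient map is then injective on each edge. If two edges have the same image, we can translate one of them by $K$ so that they share a point, and then they coincide.

Lemmas~\ref{stagequotient} and \ref{stageamalgam} now hold with the same proofs. In Theorem~\ref{limit} we start with one orbit of edges, and we use $(k+1)$-element sets in task (1) and one-point extensions of hypergraphs in task (3). We obtain a $2$-generated dense group $\Gamma$ of automorphisms of the random $(k+1)$-uniform hypergraph $X$, in which every proper nonabelian subgroup preserves a finite nonempty set. The action on $X$ is $k$-transitive and is not $(k+1)$-transitive.

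Suppose $\Gamma$ acts faithfully and $(k+1)$-transitively on a set $\Omega$. Then $\Omega$ is infinite, and its point stabilizers are maximal and nonabelian. As above, $\Omega$ is isomorphic to the set of translates of a finite nonempty $A\subseteq X$. If $|A|\geq2$, then some translate is disjoint from $A$ and another meets $A$ in exactly one point, so the action is not $2$-transitive. Hence $\Omega\cong X$, a contradiction.
\end{proof}

\section{Open Problems}

Theorem~\ref{thm_omni} does not cover all distance value sets. Our proof of Lemma~\ref{colour} needs either finitely many possible distances or enough degenerate triangles, and $\QQ\cap[1,2]$ offers neither.

\begin{ques}
Is every dense locally finite subgroup of $\Iso(\UU_{\QQ\cap[1,2]})$ omnigenous?
\end{ques}

The cutoff in Lemma~\ref{cutoff} produces norms which are not Hilbertian. For the Hilbert cube, Proposition~\ref{cube} shows that the MIF condition is not sufficient.

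\begin{ques}
Which countable groups embed densely in the unitary group of $\ell_2$? Which embed densely in the homeomorphism group of the Hilbert cube?
\end{ques}

\end{document}
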